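# Purity and Soergel modules for automorphic sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve over $\overline{\mathbb F}_p$, with $p>n$. We prove that the Ext groups between irreducible pure perverse sheaves with nilpotent singular support on $\mathrm{Bun}_{GL_n}$ are pure. We identify them with homomorphisms of graded modules over the Lie superalgebra $H^*(X,\mathcal End\,\sigma)$, where $\sigma$ is the Langlands parameter. Consequently, every arithmetic block of the automorphic category is formal, and its graded lift is the category of bounded chain complexes of these modules. For parameters with finite monodromy, Frobenius acts semisimply on all the Ext groups.

## 1. Introduction

### 1.1. Motivation

Ho and Li [HL] attach a category of graded sheaves to every Artin stack of finite type with affine stabilizers over $\overline{\mathbb F}_q$. This category becomes computable when Ext groups between pure objects are pure, for it is then a category of chain complexes of pure objects [HL, §3.7]. On $B\backslash G/B$, Soergel's Erweiterungssatz [So1] further identifies the pure objects with modules over an explicit algebra.

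Purity and formality theorems of this kind are known for flag varieties [Gi, BGS], affine Grassmannians [BF] and nilpotent cones [Ri]. Soergel [So2] proposed that they underlie Langlands duality for real groups. The proofs rest on orbit stratifications, contracting torus actions and Tate cohomology.

We establish this structure for the automorphic category of the global geometric Langlands correspondence. In positive genus, bundles have continuous moduli and the Ext groups are not of Tate type. Already for a cuspidal eigensheaf they contain $H^1(X,\mathcal End\,\sigma)$, on which Frobenius is not known to be semisimple.

### 1.2. A sketch of the argument

Deligne's theory bounds the weights of Ext groups from below. We obtain the upper bound from the Langlands equivalence of Gaitsgory and Raskin [GRa].

A pure automorphic sheaf corresponds to an ind-coherent sheaf supported at one semisimple local system. The main step is to show that its $!$-fiber there is pure. We deduce this from the purity of constant terms, using the Springer resolution for the centralizer of the local system. The bar resolution then bounds the weights from above. It also shows that taking the fiber is fully faithful on pure objects.

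### 1.3. Conventions

Fix a smooth projective geometrically connected curve over $\mathbb F_q$, with base change $X$ to $\overline{\mathbb F}_q$. Let $G=GL_n$ and $\mathsf e=\overline{\mathbb Q}_\ell$. We assume $p>n$, so that the hypotheses of [AGKRRV] on the characteristic hold. We identify each Levi subgroup of $G$ with its dual, and we enlarge $\mathbb F_q$ whenever convenient. Categories are DG-categories and $\mathcal Hom$ is the mapping complex.

Fix $q^{1/2}$ and $\iota:\mathsf e\simeq\mathbb C$. The weight of $\alpha\in\mathsf e^\times$ is $2\log_q|\iota\alpha|$. A *Weil object* is an object identified with its Frobenius translate. The mapping complex between Weil objects carries an automorphism $\phi$.

A complex $C$ with an automorphism is *pure of weight $w$* if each $H^i(C)$ is a union of finite-dimensional stable subspaces with eigenvalues of weight $w+i$. This property is preserved by extensions and filtered colimits. For sheaves on stacks of bundles, constructibility and purity are tested on quasi-compact open substacks.

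### 1.4. The main results

The category $\mathrm{Shv}_{\rm Nilp}(\mathrm{Bun}_G)$ is a direct sum of blocks $\mathcal C_\sigma$ indexed by semisimple local systems $\sigma$ of rank $n$ [AGKRRV]. Call $\sigma$ *arithmetic* if a power of Frobenius fixes its isomorphism class. Every irreducible perverse sheaf in this category that is defined over a finite field lies in an arithmetic block.

Put
$$Z=\operatorname{Aut}(\sigma),\qquad \mathfrak H=H^*(X,\mathcal End\,\sigma).$$
Then $\mathfrak H$ is a graded Lie superalgebra with $\mathfrak H^0=\mathfrak z=\operatorname{Lie}Z$. Let $\mathrm{HC}_\sigma$ be the abelian category of graded $\mathfrak H$-modules on which $\mathfrak z$ integrates to an algebraic action of $Z$. In §3.1 we define a cohomological functor
$$\mathbb V:\mathcal C_\sigma\to\mathrm{HC}_\sigma .$$
We write $\{i\}$ for the shift of grading.

**Theorem 1.4.1.** *Let $\sigma$ be arithmetic.*

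1. *Every irreducible perverse sheaf in $\mathcal C_\sigma$ descends to a pure perverse sheaf of weight $0$ over a finite field.*
2. *For any two such sheaves $F,F'$, the group $\operatorname{Ext}^i(F,F')$ is an inverse limit of finite-dimensional Frobenius modules whose eigenvalues all have weight $i$.*
3. *The functor $\mathbb V$ induces isomorphisms*
$$\operatorname{Ext}^i(F,F')\xrightarrow{\ \sim\ }\operatorname{Hom}_{\mathrm{HC}_\sigma}(\mathbb VF,\mathbb VF'\{i\}),$$
*and $\operatorname{Ext}^s_{\mathrm{HC}_\sigma}(\mathbb VF,\mathbb VF'\{i\})=0$ for $s>0$.*

The inverse limit appears because $\mathrm{Bun}_G$ is not quasi-compact.

Let $\mathrm{SMod}_\sigma\subset\mathrm{HC}_\sigma$ consist of finite direct sums of the modules $\mathbb VF\{i\}$. We call these *Soergel modules*. Let $\mathcal D_\sigma\subset\mathcal C_\sigma$ be the stable subcategory generated by the irreducible perverse sheaves. Let
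$$\mathcal D^{\rm gr}_\sigma\subset\lim_U\mathrm{Shv}_{{\rm gr},c}(U)$$
be the stable subcategory generated by their graded lifts $\mathrm{gr}(F)\langle i\rangle$ in the sense of [HL]. Here $U$ runs over the quasi-compact open substacks of $\mathrm{Bun}_G$.

**Theorem 1.4.2.** *For arithmetic $\sigma$, the weight complex functor and $\mathbb V$ give an equivalence*
$$\mathcal D_\sigma^{\rm gr}\simeq\mathrm{Ch}^b(\mathrm{SMod}_\sigma),$$
*and this category embeds fully faithfully in $D^b(\mathrm{HC}_\sigma)$. The DG-category spanned by the irreducible perverse sheaves in $\mathcal C_\sigma$ is formal. Thus $\mathcal D_\sigma$ is the category of perfect DG-modules over their Ext algebra.*

**Theorem 1.4.3.** *Give $\sigma$ the Weil structure of §2.2, and let $F,F'$ be as above. The Frobenius eigenvalues on $\operatorname{Ext}^*(F,F')$ lie in one coset of the group generated by $q$ and the eigenvalues on $H^1(X,\mathcal End\,\sigma)$.*

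*If Frobenius is semisimple on $H^1(X,\mathcal End\,\sigma)$, then each $\operatorname{Ext}^i(F,F')$ is a product of Frobenius eigenspaces. This hypothesis holds when $\sigma$ has finite monodromy.*

**Remark 1.4.4.** We treat only $GL_n$, where the Langlands equivalence in characteristic $p$ is available on all components. We do not characterize $\mathrm{SMod}_\sigma$ intrinsically inside $\mathrm{HC}_\sigma$, and we do not prove the general semisimplicity conjecture.

### 1.5. An outline of the paper

In §2 we recall the Langlands equivalence and study the constant terms and spectral supports of pure sheaves. In §3 we construct $\mathbb V$ and prove that it preserves purity. The main theorems are deduced in §4. Appendix A contains a lemma on inverse limits of Frobenius modules.

## 2. Automorphic sheaves: Langlands duality and weights

We collect the results that we quote in §2.1. The remaining subsections give three consequences of the theory of weights, for which we use [BBD] and its extension to stacks [Su].

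### 2.1. The Langlands equivalence

For an algebraic group $H$, let $\mathrm{LS}_H$ be the stack of $H$-local systems on $X$ with restricted variation [AGKRRV]. It is a disjoint union of quasi-smooth formal algebraic stacks, with tangent complex $R\Gamma(X,\mathfrak h_\tau)[1]$ at $\tau$. For reductive $H$, each component has a unique closed point, which is a semisimple local system. For a Levi subgroup $H$ of $G$, an irreducible $H$-local system is the only point of its component, and the nilpotent singular support condition there is the zero section.

For a parabolic $P$ with Levi quotient $L$, write $\mathsf p,\mathsf q$ for the maps induced by $P\to H$ and $P\to L$, on both bundles and local systems. Put
$$\mathrm{Eis}=\mathsf p_!\mathsf q^*,\qquad \mathrm{Eis}^{\rm spec}=\mathsf p_*\mathsf q^* .$$
We normalize $\mathrm{Eis}$ as in [GRa], by a translation of $\mathrm{Bun}_L$ and a shift on each component. Here and in the Hecke functors $\mathsf H_V$, each normalizing shift $[d]$ is accompanied by the twist $(d/2)$. Let $\mathrm{CT}$ be the right adjoint of $\mathrm{Eis}$.

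**Theorem 2.1.1.** *Let $H$ be a Levi subgroup of $G$.*

(a) [AGKRRV, §14] *A sheaf $K$ on $\mathrm{Bun}_H$ has nilpotent singular support if and only if $\mathsf H_V(K)$ lies in $\mathrm{Shv}(\mathrm{Bun}_H)\otimes\mathrm{QLisse}(X)$ for every $V$. In that case it lies in $\mathrm{Shv}_{\rm Nilp}(\mathrm{Bun}_H)\otimes\mathrm{QLisse}(X)$.*

(b) [GRa] *There is an equivalence*
$$\mathbb L_H:\mathrm{Shv}_{\rm Nilp}(\mathrm{Bun}_H)\simeq\mathrm{IndCoh}_{\rm Nilp}(\mathrm{LS}_H).$$
*It carries $\mathsf H_V$ to tensor product with the universal local system associated with $V$.*

(c) [GRa] *There are isomorphisms $\mathbb L_H\circ\mathrm{Eis}\simeq\mathrm{Eis}^{\rm spec}\circ\mathbb L_L$.*

(d) [AG, §13; GRa] *The block of a reducible local system is generated under colimits by Eisenstein series from proper parabolics.*

(e) [FGV, Ga] *Let $\tau$ be irreducible and let $\mu$ be a character of $\operatorname{Aut}(\tau)$. Let $\delta_\mu$ be the image of the corresponding skyscraper under the right adjoint $\mathrm{IndCoh}\to\mathrm{IndCoh}_{\rm Nilp}$. Then $\mathbb L_H^{-1}(\delta_\mu)$ is a shift of the irreducible perverse sheaf obtained by restricting the Hecke eigensheaf of $\tau$ to one component. If $\tau$ is arithmetic, this sheaf descends to a pure sheaf.*

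In (e), the eigensheaf of [FGV, Ga] is matched with a skyscraper by (b), since the category of eigensheaves with a given irreducible eigenvalue is $\mathrm{Vect}$.

We use the theorem in its Frobenius-equivariant form. The functor in (b) and the isomorphism in (c) are constructed from Hecke functors and Whittaker coefficients, which are defined over $\mathbb F_q$. They are therefore equivariant by transport of structure. An overall constant twist in (c) will not matter.

### 2.2. Arithmetic blocks

From now on $\sigma$ is arithmetic. Write
$$\sigma=\bigoplus_a\sigma_a\otimes\mathsf e^{m_a}$$
with the $\sigma_a$ irreducible and distinct. After enlarging $\mathbb F_q$, each $\sigma_a$ has a Weil structure with determinant of finite order. It is pure of weight $0$ by [La].

With this structure, Frobenius acts trivially on $Z=\prod_a GL_{m_a}$. By [De], its eigenvalues on $\mathfrak H^i$ have weight $i$.

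**Proposition 2.2.1.** *Every irreducible perverse sheaf $F\in\mathcal C_\sigma$ descends to a pure sheaf of weight $0$ over a finite field.*

*Proof.* For irreducible $\sigma$, the objects $\delta_\mu$ generate the block under colimits, because its component has a single point. The functor $\mathrm{Eis}$ sends mixed constructible complexes on one component to mixed constructible complexes. By (d), (e) and induction on the Levi subgroup, $\mathcal C_\sigma$ is thus generated under colimits by mixed constructible complexes.

Choose a quasi-compact open $U$ meeting the support of $F$. Then $F|_U$ is a perverse constituent of one of these generators. It therefore descends to a finite field, where it is pure. Twist it to weight $0$ and take the intermediate extension. ∎

This proves Theorem 1.4.1(1). In the rest of the paper, $F$ and $F'$ denote irreducible perverse sheaves in $\mathcal C_\sigma$ with pure Weil structures of weight $0$.

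### 2.3. Constant terms

**Proposition 2.3.1.** *For every parabolic, $\mathrm{CT}(F)$ is pure of weight $0$ and has nilpotent singular support.*

*Proof.* Drinfeld and Gaitsgory [DG] deduce from Braden's theorem [Br] an isomorphism
$$\mathsf q_*\mathsf p^!\simeq\mathsf q^-_!(\mathsf p^-)^*,$$
where the minus sign refers to the opposite parabolic. Their proof applies to $\ell$-adic sheaves. The left side does not lower weights and the right side does not raise them. Both preserve constructibility, since $\mathsf q$ has finite type and unipotent relative stabilizers. This proves purity.

The restriction property of geometric Satake (see [BG]) gives a finite filtration on $(\mathrm{CT}\times\mathrm{id}_X)\,\mathsf H_V(F)$. Its graded pieces are $\mathsf H_{V'}\mathrm{CT}(F)$, where $V'$ runs over the weight spaces in $V$ for the center of $L$. All these pieces are pure of one weight. The connecting maps therefore vanish geometrically on each quasi-compact open, by [BBD, 5.1.15] and [Su].

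On each such open, $\mathsf H_{V'}\mathrm{CT}(F)$ is thus a summand of an object of $\mathrm{Shv}\otimes\mathrm{QLisse}(X)$. Membership in this subcategory can be tested on quasi-compact opens, because $\mathrm{QLisse}(X)$ is dualizable. Every irreducible representation of $L$ is a summand of some $V'$, so Theorem 2.1.1(a) applies. ∎

### 2.4. Spectral support

**Proposition 2.4.1.** *The sheaf $\mathbb L_GF$ is set-theoretically supported at the closed point $\sigma$.*

*Proof.* Let $V$ be the standard representation. By relative hard Lefschetz and the decomposition theorem, $\mathsf H_V(F)$ is a locally finite direct sum of shifted irreducible perverse sheaves. Each lies in $\mathrm{Shv}_{\rm Nilp}\otimes\mathrm{QLisse}(X)$, so is an external product with an irreducible local system on $X$. Applying $\mathbb L_G$ gives
$$\mathbb L_GF\otimes\mathcal E_{\rm univ}\simeq\bigoplus_{\mathcal E}\mathcal G_{\mathcal E}\boxtimes\mathcal E, \tag{2.4.2}$$
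with $\mathcal E$ running over irreducible local systems.

Suppose that $\mathbb L_GF$ is nonzero away from $\sigma$. Take an atlas of the reduced complement and stratify it. We obtain a smooth affine scheme mapping to the complement, on which the $!$-pullback of $\mathbb L_GF$ is nonzero. This pullback is a quasi-coherent complex, so its derived fiber at some point is nonzero.

Let $\tau$ be the local system at that point, with coefficients in the residue field $\mathsf e'$. Take the fiber of (2.4.2) and then its cohomology. This exhibits $\tau$ as a summand of a direct sum of local systems $\mathcal E\otimes\mathsf e'$. Hence $\tau\simeq\sigma\otimes\mathsf e'$, a contradiction. ∎

## 3. The Soergel functor: construction and purity

After defining $\mathbb V$, we pair $\mathbb L_GF$ with three families of coherent sheaves. They are attached in turn to a maximal torus of $Z$, to a Borel subgroup, and to $Z$ itself.

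### 3.1. The construction

Let $i:BZ\to\mathrm{LS}_G$ be the closed embedding at $\sigma$. For $K\in\mathcal C_\sigma$, put
$$M(K)=i^!\,\mathbb L_GK\in\operatorname{Rep}(Z),\qquad \mathbb VK=H^*(M(K)).$$

We recall the description of sheaves on a formal neighborhood [GRo, Chs. 7–9]. The tangent Lie algebra $R\Gamma(X,\mathcal End\,\sigma)$ acts on $!$-fibers at $\sigma$, so $\mathbb VK$ belongs to $\mathrm{HC}_\sigma$. On sheaves supported at $\sigma$, the functor $i^!$ is monadic. Its monad $\mathcal A=i^!i_*$ satisfies
$$H^*(\mathcal AW)=U(\mathfrak H)\otimes_{U(\mathfrak z)}H^*(W). \tag{3.1.1}$$
By the Poincaré–Birkhoff–Witt theorem, the right side is $\Lambda^\bullet\mathfrak H^1\otimes\operatorname{Sym}^\bullet\mathfrak H^2\otimes H^*(W)$. Thus $\mathcal A$ preserves pure complexes of any given weight.

The goal of this section is the following.

**Theorem 3.1.2.** *The complex $M(F)$ is pure, of a weight independent of $F$. In each degree of $\mathbb VF$, every irreducible representation of $Z$ has finite multiplicity.*

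### 3.2. The torus

Order the irreducible summands of $\sigma$, with repetitions. This determines a parabolic $P=L\ltimes N$ and an irreducible $L$-local system $\sigma_L$. The group $T=Z\cap L$ is both the center of $L$ and a maximal torus of $Z$. The group $B=Z\cap P$ is a Borel subgroup of $Z$. Let $\mathfrak u$ be the Lie algebra of its unipotent radical.

For $H=T,B,Z$, let $Y_H$ be the derived stack of $H$-local systems on $\mathbb P^1$:
$$Y_H=(\mathrm{pt}\times_{\mathfrak h(-1)}\mathrm{pt})/H.$$
Its classical truncation is $BH$. Fix a finite map $f:X\to\mathbb P^1$ over $\mathbb F_q$. The rule $(\tau_a)\mapsto\bigoplus_a\sigma_a\otimes f^*\tau_a$ gives a Frobenius-equivariant diagram
$$
\begin{array}{ccccc}
Y_T&\longleftarrow&Y_B&\xrightarrow{\ v\ }&Y_Z\\
\downarrow{\scriptstyle t}&&\downarrow&&\downarrow{\scriptstyle u}\\
\mathrm{LS}_L&\longleftarrow&\mathrm{LS}_P&\longrightarrow&\mathrm{LS}_G .
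\end{array}
$$
On the cohomology of the adjoint local systems, each vertical map is an isomorphism in degrees $0$ and $2$. In particular, $t$ is a quasi-smooth closed embedding with normal space $H^1(X,\mathfrak l_\sigma)$. For a character $\lambda$ of $T$, set
$$\kappa_\lambda=t_*(\mathcal O_{Y_T}\otimes\lambda).$$
This object has zero singular support.

**Lemma 3.2.1.** *The complexes $\mathcal Hom(\mathrm{Eis}^{\rm spec}\kappa_\lambda,\mathbb L_GF)$ are finite-dimensional and pure, of a weight $c$ independent of $\lambda$ and $F$.*

*Proof.* Let $D_\mu=\mathbb L_L^{-1}(\delta_\mu)$, with the Weil structure transported from the spectral side. By Theorem 2.1.1(e), it is pure of some weight $w_\mu$.

Take a rational point $x$ and the standard representation of one factor of $L$. The corresponding Hecke functor at $x$ preserves weights. It sends $D_\mu$ to $D_{\mu+\epsilon}\otimes\sigma_{a,x}$, where $\epsilon$ is the basic character of that factor and $\sigma_a$ is its local system. Since $\sigma_{a,x}$ has weight $0$, the number $w_\mu$ is a constant $w$.

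The complex $\mathcal Hom(\kappa_\lambda,\delta_\mu)$ vanishes unless $\lambda=\mu$. For $\lambda=\mu$, the Koszul filtration has graded pieces $\Lambda^kH^1(X,\mathfrak l_\sigma)[-k]$. The complex is therefore finite-dimensional and pure of weight $0$.

By adjunction and Proposition 2.3.1,
$$\mathcal Hom(\mathrm{Eis}^{\rm spec}\kappa_\lambda,\mathbb L_GF)\simeq\mathcal Hom(\kappa_\lambda,\mathbb L_L\mathrm{CT}(F)).$$
Only the summand $K$ of $\mathrm{CT}(F)$ with parameter $\sigma_L$ and central character $\lambda$ contributes. It lies in the category generated under colimits by $D_\lambda$, so all its perverse constituents are the irreducible sheaf underlying $D_\lambda$. There are finitely many of them, as one sees on a quasi-compact open meeting that sheaf's support.

Since $K$ is pure of weight $0$, its perverse filtration has graded pieces $D_\lambda\otimes C$, with $C$ finite-dimensional and pure of weight $-w$. The lemma follows. ∎

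### 3.3. The Borel subgroup

Put $\mathcal Q=\mathrm{LS}_P\times_{\mathrm{LS}_L}Y_T$. We have maps
$$\mathsf q:\mathcal Q\to Y_T,\qquad \mathsf p:\mathcal Q\to\mathrm{LS}_G,\qquad j:Y_B\to\mathcal Q.$$
The composite $s:Y_T\to Y_B\to\mathcal Q$ is a section of $\mathsf q$.

Call a Weil perfect complex on $Y_T$ or on $\mathcal Q$ *good* if it is a finite iterated extension of Weil objects $\mathcal O\otimes\lambda\otimes C$. Here $\lambda$ is a character of $T$, and $C$ is finite-dimensional and pure of weight $0$. The next lemma uses the weight decomposition on a $\Theta$-stratum, as in [Ha].

**Lemma 3.3.1.** *A Weil perfect complex $E$ on $\mathcal Q$ is good if $s^*E$ is good.*

*Proof.* Choose a cocharacter $\gamma$ of $T$ with positive weights on $\mathfrak n=\operatorname{Lie}N$. Frame the local systems at $x$, and filter $N$ by its central series. Each step is governed by a relative cohomology complex $R\Gamma(X,x;\mathcal W)$, which lies in degrees $1$ and $2$ and has positive $\gamma$-weights. Hence
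$$\mathcal Q=\operatorname{Spec}R/(T\ltimes N),$$
where $R$ is obtained from the algebra of functions on $Y_T$ by adjoining generators of negative $\gamma$-weight.

It follows that $\mathsf q_*\mathcal O_{\mathcal Q}=C^*(\mathfrak n,R)$ has nonpositive $\gamma$-weights, with weight-zero part $\mathcal O_{Y_T}$. Let $K,K'\in\operatorname{Perf}(Y_T)$ have $\gamma$-weights $k,k'$. Then
$$\mathcal Hom(\mathsf q^*K,\mathsf q^*K')=
\begin{cases}0,&k>k',\\ \mathcal Hom(K,K'),&k=k'.\end{cases}$$

The line bundles $\mathcal O\otimes\lambda$ generate $\operatorname{Perf}(\mathcal Q)$. Indeed, $\mathcal Q$ is affine over $B(T\ltimes N)$, and finite-dimensional representations of $T\ltimes N$ are extensions of characters. We thus have a Frobenius-stable semiorthogonal decomposition of $\operatorname{Perf}(\mathcal Q)$ indexed by $k$.

Consequently $E$ has a canonical finite filtration with graded pieces $\mathsf q^*E_k$, where $E_k$ has $\gamma$-weight $k$. Since $s^*\mathsf q^*=\mathrm{id}$, the complex $E_k$ is the weight-$k$ summand of $s^*E$. It is good, so $E$ is good. ∎

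**Proposition 3.3.2.** *For every finite-dimensional representation $W$ of $B$, the complex*
$$\mathcal Hom\big(v_*(\mathcal O_{Y_B}\otimes W),\,u^!\mathbb L_GF\big)$$
*is finite-dimensional and pure of weight $c$.*

*Proof.* On classical stacks, $j$ is the inclusion of the orbit of the split local system in $\operatorname{Spec}R$. This is an orbit of the unipotent group $N$ in an affine scheme, so it is closed.

The relative tangent complex of $j$ at this point is the fiber of
$$R\Gamma(\mathbb P^1,\mathfrak u)[1]\to R\Gamma(X,\mathfrak n_\sigma)[1],$$
which is $H^1(X,\mathfrak n_\sigma)[-1]$. Thus $j$ is a quasi-smooth closed embedding. The fiber of its conormal bundle $\mathcal I$ has Frobenius weight $-1$.

Let $E=j_*(\mathcal O_{Y_B}\otimes W)$, a perfect complex. The complex $j^*E$ has a canonical finite filtration with graded pieces $\Lambda^k\mathcal I[k]\otimes W$. The $k$-th piece lies in degree $-k$ and has Frobenius weight $-k$. A Weil vector bundle on $Y_T$ is determined by its restriction to $BT$. Hence $s^*E$ is good, and so is $E$ by Lemma 3.3.1.

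By base change, $\mathsf p_*(\mathcal O_{\mathcal Q}\otimes\lambda)=\mathrm{Eis}^{\rm spec}\kappa_\lambda$. The complex in the statement is $\mathcal Hom(\mathsf p_*E,\mathbb L_GF)$, so Lemma 3.2.1 finishes the proof. ∎

### 3.4. The centralizer

Put $S=\operatorname{Sym}(\mathfrak z(-1)[-2])$. This algebra is pure of weight $0$. Linear Koszul duality [AG, MR] identifies $\mathrm{IndCoh}(Y_Z)$ with $Z$-equivariant $S$-modules, by $!$-restriction to $BZ$. It identifies singular support with the support of the cohomology module. Under this equivalence, $u^!\mathbb L_GF$ corresponds to $M=M(F)$.

The same description applies to $Y_B$, with $S_B=\operatorname{Sym}(\mathfrak b(-1)[-2])$. Up to a fixed character, shift and Tate twist, $v^!$ becomes restriction and $\mathcal O_{Y_B}$ becomes the augmentation module $\mathsf e$.

*Proof of Theorem 3.1.2.* Pass to the left adjoint of $v^!$. For a suitable character $\lambda_0$ of $B$, the object $v_*(\mathcal O_{Y_B}\otimes\lambda_0)$ corresponds, up to a fixed shift and twist, to
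$$R\Gamma(Z/B,\,S\otimes_{S_B}\mathsf e).$$
Up to regrading, this is the algebra of derived functions on the Springer resolution $T^*(Z/B)$. By the theorems of Kostant and Hesselink [Ko, He], its higher cohomology vanishes and it equals $S\otimes_{S^Z}\mathsf e$. Moreover $S$ is free over $S^Z$.

Apply Proposition 3.3.2 to $\lambda_0\otimes W$, for every irreducible representation $W$ of $Z$. We find that
$$K=R\!\operatorname{Hom}_{S^Z}(\mathsf e,M)\in\operatorname{Rep}(Z)$$
is pure, of a weight independent of $F$. Each of its $Z$-multiplicity complexes is finite-dimensional.

Let $\mathfrak m\subset S^Z$ be the augmentation ideal. The map $u$ induces an isomorphism on $H^2$, and hence on the spaces of singular directions. Since $\mathbb L_GF$ has nilpotent singular support, so does $u^!\mathbb L_GF$ [AG, §7]. Thus $\mathfrak m$ acts locally nilpotently on $H^*(M)$, and
$$M=\operatorname*{colim}_k R\!\operatorname{Hom}_{S^Z}(S^Z/\mathfrak m^k,M).$$

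The graded pieces of this filtration are $(\mathfrak m^k/\mathfrak m^{k+1})^*\otimes K$. They are pure of the same weight as $K$, so $M$ is too. The complex $(\mathfrak m^k/\mathfrak m^{k+1})^*$ is finite-dimensional and lies in degrees at most $-2k$. Hence only finitely many pieces contribute to a given representation of $Z$ in a given degree. ∎

## 4. Hom-purity and graded lifts

We now compare two bounds on weights, and then draw the consequences for graded sheaves and for Frobenius.

### 4.1. Purity and full faithfulness

*Proof of Theorem 1.4.1(2) and (3).* For each quasi-compact open $U$, the space $\operatorname{Ext}^i(F|_U,F'|_U)$ is finite-dimensional and has weights at least $i$ [Su, Prop. 3.9]. By the Mittag-Leffler condition,
$$\operatorname{Ext}^i(F,F')=\lim_U\operatorname{Ext}^i(F|_U,F'|_U).$$
Let $\alpha\in\mathsf e^\times$ have weight $w$. In the notation of Appendix A, we obtain
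$$\operatorname{Ext}^i(F,F')_\alpha=0\qquad\text{for } i>w. \tag{4.1.1}$$

By Proposition 2.4.1 and the monadicity of $i^!$,
$$\mathcal Hom(F,F')=\operatorname{Tot}C^\bullet,\qquad C^s=\mathcal Hom_{\operatorname{Rep}(Z)}\big(\mathcal A^sM(F),M(F')\big).$$
By Theorem 3.1.2 and (3.1.1), the complexes $\mathcal A^sM(F)$ and $M(F')$ are pure of the same weight. The latter has finite multiplicities in each degree. Therefore $H^i(C^s)$ is an inverse limit of finite-dimensional Frobenius modules with eigenvalues of weight $i$.

By Lemma A.1, each $C^s_\alpha$ is concentrated in degree $w$, and is zero unless $w$ is an integer. The same lemma gives $\mathcal Hom(F,F')_\alpha=\operatorname{Tot}C^\bullet_\alpha$. This complex has no cohomology in degrees below $w$, and
$$\operatorname{Ext}^{w+s}(F,F')_\alpha=H^s\big(H^w(C^\bullet)_\alpha\big)\qquad(s\ge0). \tag{4.1.2}$$
Together with (4.1.1), this shows that $\alpha$ occurs only in degree $w$. This proves (2).

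Since $Z$ is reductive, (3.1.1) identifies $H^*(\mathcal A^{\bullet+1}M(F))$ with the bar resolution of $\mathbb VF$ by projective objects of $\mathrm{HC}_\sigma$. So the complex $H^w(C^\bullet)$ computes $\operatorname{Ext}^\bullet_{\mathrm{HC}_\sigma}(\mathbb VF,\mathbb VF'\{w\})$.

Take the product of (4.1.2) over all $\alpha$ of weight $w$. For $s=0$ we get the isomorphism in (3). It is induced by $\operatorname{Tot}C^\bullet\to C^0$, and hence by $\mathbb V$. For $s>0$, (4.1.1) gives the vanishing in (3). ∎

### 4.2. The graded lift and formality

*Proof of Theorem 1.4.2.* By [HL, §2.6], the mapping complex from $\mathrm{gr}(F)$ to $\mathrm{gr}(F')\langle k\rangle$ over $U$ is the part of $\mathcal Hom(F|_U,F'|_U)$ with eigenvalues of weight $k$. Pass to the limit over $U$. By Theorem 1.4.1,
$$\mathcal Hom\big(\mathrm{gr}(F),\mathrm{gr}(F')\langle k\rangle[k]\big)\simeq\operatorname{Hom}_{\mathrm{HC}_\sigma}(\mathbb VF,\mathbb VF'\{k\}), \tag{4.2.1}$$
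concentrated in degree $0$.

Finite sums of the objects $\mathrm{gr}(F)\langle k\rangle[k]$ therefore form an ordinary additive category equivalent to $\mathrm{SMod}_\sigma$. It is idempotent complete, because each generator has endomorphism ring $\mathsf e$. It generates $\mathcal D^{\rm gr}_\sigma$, so it is the heart of a bounded weight structure. As this heart is an ordinary category, the weight complex functor is an equivalence [HL, §3.1]. The vanishing in Theorem 1.4.1(3) shows that $\mathrm{Ch}^b(\mathrm{SMod}_\sigma)\to D^b(\mathrm{HC}_\sigma)$ is fully faithful.

For formality, consider the DG-category whose objects are the sheaves $F$ and whose mapping complexes are
$$\bigoplus_k\mathcal Hom\big(\mathrm{gr}(F),\mathrm{gr}(F')\langle k\rangle\big).$$
By Theorem 1.4.1(2), forgetting the grading identifies it with the full subcategory of $\mathcal C_\sigma$ on these objects. By (4.2.1), the $k$-th summand has cohomology only in degree $k$. Truncate that summand to degrees at most $k$, and then project to its $k$-th cohomology. Both steps respect composition and are quasi-isomorphisms. This proves formality.

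Finally, $\mathcal D_\sigma$ has a bounded $t$-structure and so is idempotent complete. It is therefore the category of perfect modules over this DG-category. ∎

### 4.3. The action of Frobenius

*Proof of Theorem 1.4.3.* By Theorem 1.4.1(3), $\operatorname{End}_{\mathrm{HC}_\sigma}(\mathbb VF)=\mathsf e$. Frobenius acts locally finitely on $\mathbb VF$. It commutes with $Z$ and is compatible with its own action on $\mathfrak H$.

Let $\Gamma$ be the group generated by the eigenvalues on $\mathfrak H$. These eigenvalues are $1$, $q$ and the eigenvalues on $\mathfrak H^1$. Grouping the generalized eigenspaces of $\mathbb VF$ by cosets of $\Gamma$ decomposes it in $\mathrm{HC}_\sigma$. Since $\mathbb VF$ is indecomposable, only one coset occurs. The same holds for $F'$, so the first assertion follows from Theorem 1.4.1(3).

Suppose that Frobenius is semisimple on $\mathfrak H^1$, and hence on $\mathfrak H$. Its unipotent part on $\mathbb VF$ then commutes with $\mathfrak H$. It is thus a scalar, and so equals the identity. Frobenius is therefore semisimple on $\mathbb VF$ and $\mathbb VF'$, and the space of homomorphisms between them is a product of eigenspaces.

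If $\sigma$ has finite monodromy, then after enlarging $\mathbb F_q$ the module $\mathfrak H^1$ is a summand of a sum of copies of $H^1$ of a finite étale cover of $X$. Frobenius is semisimple there by Weil's theorem for Jacobians. ∎

## Appendix A. Generalities on Frobenius modules

For a complex $C$ of $\mathsf e[\phi^{\pm1}]$-modules and $\alpha\in\mathsf e^\times$, let
$$C_\alpha=\lim_k\operatorname{Cone}\big((\phi-\alpha)^k:C\to C\big)$$
be its derived completion at $\alpha$.

**Lemma A.1.** *The functor $C\mapsto C_\alpha$ commutes with limits. Suppose that each $H^i(C)$ is an inverse limit of finite-dimensional modules. Then $H^i(C_\alpha)$ is the inverse limit $H^i(C)_\alpha$ of their generalized $\alpha$-eigenspaces, and $H^i(C)=\prod_\alpha H^i(C)_\alpha$.*

*Proof.* Cones and limits commute with limits, which gives the first assertion. Since $\mathsf e[\phi^{\pm1}]$ is a principal ideal domain, $C$ is the product of its shifted cohomology modules. We may therefore assume that $C=\lim_jH_j$ with each $H_j$ finite-dimensional.

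Higher inverse limits of finite-dimensional spaces vanish, so this is also a derived limit. The completion of $H_j$ at $\alpha$ is its generalized $\alpha$-eigenspace, and $H_j$ is functorially the product of these eigenspaces. Passing to the limit proves the lemma. ∎
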